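\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=0.8in]{geometry}
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\La}{\Lambda}
\newcommand{\Ca}{\operatorname{Cap}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\title{Every line defect in last passage percolation\\ is pinning or invisible}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study exponential last passage percolation in which the weights in a strip of fixed width around the diagonal are replaced by weights with an arbitrary light-tailed law. We prove that such a defect either changes the time constant, or changes all passage times over distance $N$ by $o(N^{1/3})$. In contrast to half-space, no new limit process appears at the depinning transition. We then determine this transition for every such law, although its location $\lambda_c$ is not explicit. Below $\lambda_c$ the effect of the defect has order $N^{1/3}/\log N$ and, to leading order, does not depend on the defect. At $\lambda_c$ it is $O(N^{1/3-c})$. Above $\lambda_c$ the excess time constant is $\exp(-(a+o(1))/(\lambda-\lambda_c))$.
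\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Background.} Exponential last passage percolation (LPP) is a basic solvable model in the Kardar--Parisi--Zhang (KPZ) class. Its passage times fluctuate on the scale $N^{1/3}$ and converge to the directed landscape~\cite{DOV,DV}. How do they react to a line which attracts or repels the optimal path? The question goes back to Kardar~\cite{Ka}.

When the line is a wall, the answer is known for special laws of the wall weights. There is an unbound phase and a pinned phase, and between them a window of width $N^{-1/3}$ in which new limits appear. These include the Baik--Rains crossover laws~\cite{BR}, the half-space Airy stat process of Betea--Ferrari--Occelli~\cite{BFO}, and the half-space KPZ fixed point and directed landscape~\cite{Zh,DZ,Ch}. These results rest on exact formulas, which exist for one family of wall laws in each model.

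Half-space LPP is LPP with weights that are symmetric about the diagonal. Without the symmetry the line is a \emph{defect}, and no formulas are known. The most studied example is the slow bond in TASEP~\cite{JL,Se}, where the diagonal weights have rate $1-\epsilon$. Basu--Sidoravicius--Sly~\cite{BSS} proved that every $\epsilon>0$ increases the time constant. Sarkar--Sly--Zhang~\cite{SSZ} proved that the increase is smaller than any power of $\epsilon$. Series expansions suggest that it is of the form $e^{-a/\epsilon}$~\cite{CLST}, in line with the prediction that a line defect is a marginal perturbation~\cite{TL,BK,HN}.

The slow bond is a small positive perturbation of the solvable model, and its threshold is the solvable model itself. For a general defect, such as constant weights on the diagonal or a stretch of fast and slow bonds, the threshold lies far from any solvable point. I am not aware of an earlier result on the critical behavior in this situation.

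\paragraph{Main contribution.} We treat all defects of fixed width whose weights have stretched exponential tails, with no smallness or sign assumption. A defect which does not change the time constant is invisible on the KPZ scale (Theorem~\ref{thm:dich}). For a defect of variable strength, we find the behavior below, at and above the depinning point (Theorem~\ref{thm:trans}).

The proof is a renormalization argument. Follow a long unperturbed geodesic, cut it into pieces of duration $t$, and re-optimize each piece in the presence of the defect. The mean gain $p(t)$ of a piece, summed over the positions of the defect, is superadditive. Since a geodesic spends time of order $t^{1/3}$ on a line, $p(t)/t$ is dimensionless. It is therefore an increasing running coupling, which starts from a finite value and stays bounded if the defect does not pin. We show that it can converge only if the defect disappears in the limit. Once the defect is small, we replace it by a smooth potential and obtain $p\mapsto p+\beta p^2$ under doubling of the scale, with a universal $\beta>0$.

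Several ingredients come from earlier work. Accumulating improvements along a geodesic over many scales is the idea of~\cite{BSS}. The recursion for the visits of near-geodesics to a line follows~\cite{SSZ}. Comparing with two coupled stationary models and using their partial independence is from~\cite{BBS}. The environment seen from a geodesic was described in~\cite{DSV,MSZ}.

\paragraph{Motivation.} The authors of~\cite{BFO} expect their process to be universal, and the first test of universality is to change the law of the weights on the line. Our results settle this test for a line that can be crossed. They do not settle it for a wall with an arbitrary law. There a critical geodesic should touch the line of order $t^{2/3}$ times, and our monotone quantity is no longer dimensionless.

\paragraph{Outline.} Section~\ref{sec:res} states the results. Section~\ref{sec:stat} introduces the stationary setting and the running coupling. Section~\ref{sec:rig} proves Theorem~\ref{thm:dich}. Section~\ref{sec:small} analyzes small defects, and Section~\ref{sec:flow} proves Theorem~\ref{thm:trans}. Appendix~\ref{app:std} contains estimates for the unperturbed model, and Appendix~\ref{app:pos} shows that $\beta>0$.

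\paragraph{Notations.} The constants $c,C>0$ change from line to line. Until Section~\ref{sec:trans} they depend on the defect only through its width and tail bound. A random variable $\xi$ has \emph{size} $A$ if $\Pb(|\xi|>KA)\le Ce^{-K^c}$ for all $K\ge1$. In each proof $\La$ is a large power of the logarithm of a stated parameter. An event is \emph{negligible} if its probability is at most $Ce^{-\La^c}$, which is below any fixed power of that parameter. In natural units our variables have size polynomial in the parameter, so by H\"older's inequality negligible events can be dropped from expectations. We omit integer parts.

\section{Model and main results}\label{sec:res}

\subsection{Last passage percolation with a line defect}

Let $(\omega_v)_{v\in\Z^2}$ be i.i.d.\ exponential with mean $1$. Let $T(u,v)$ be the maximal weight of an up-right path from $u$ to $v$.

A \emph{defect} of width $W\ge0$ is a field $\omega'$ which equals $\omega$ outside the strip $\{(i,j):|j-i|\le W\}$. We assume that the columns $(\omega_{i,j},\omega'_{i,j})_{|j-i|\le W}$ are i.i.d.\ in $i$ and independent of the weights outside the strip. We also assume that $\E\exp(|\omega'_v|^\alpha)<\infty$ for some $\alpha>0$. The joint law within a column is arbitrary. With $T'$ the passage times for $\omega'$, set
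\begin{equation}
F=\lim_{N\to\infty}\frac{T'((1,1),(N,N))}{N}-4,\qquad e_N=\sup_{u\le v}|T'(u,v)-T(u,v)|,
\end{equation}
where the supremum is over all $u,v\in\{1,\dots,N\}\times\Z$. We will see that $F\ge0$. The defect \emph{pins} if $F>0$.

\subsection{The dichotomy}

\begin{thm}\label{thm:dich}
If a defect does not pin, then $\E e_N=o(N^{1/3})$.
\end{thm}

Thus every KPZ scaling limit of $T$ is also that of $T'$. This covers the GUE Tracy--Widom law, the Airy$_2$ process, the directed landscape and, for stationary initial data, the Airy$_{\rm stat}$ process.

\subsection{The depinning transition}

Let $\mathcal A$ be the Airy$_2$ process. Let $B$ and $R$ be a two-sided standard Brownian motion and a two-sided three-dimensional Bessel process, both vanishing at $0$. Taking the three independent, define
\begin{equation}
\fm(x)=\E\max_{y\in\mathbb R}\big(R(y)+B(y)+\mathcal A(y-x)-(y-x)^2\big),\qquad\kappa=\fm''(0).
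\end{equation}
We will show that $\fm$ is smooth and that $\kappa>0$.

Consider a family of defects $\omega'_v=X_v+\lambda Y_v$ in the strip, with $\lambda\in\mathbb R$ and $Y_v>0$. The pair $(X,Y)$ satisfies the independence and tail assumptions above. Every defect belongs to such a family.

\begin{thm}\label{thm:trans}
There is $\lambda_c\in\mathbb R$ such that $F(\lambda)>0$ if and only if $\lambda>\lambda_c$. Moreover:
\begin{itemize}
\item[(a)] For $\lambda<\lambda_c$, $\E e_N$ is of exact order $N^{1/3}/\log N$. If $T'$ and $T''$ come from two such defects on the same $\omega$, of any laws and widths, then
\[
\E\sup_{u\le v}|T'(u,v)-T''(u,v)|=o(N^{1/3}/\log N).
\]
\item[(b)] For $\lambda=\lambda_c$, $\E e_N\le CN^{1/3-c}$.
\item[(c)] There is $\fc\in(0,\infty)$, depending on the family, such that
\begin{equation}
\lim_{\lambda\downarrow\lambda_c}(\lambda-\lambda_c)\log F(\lambda)=-\frac{32}{3\kappa\fc}.
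\end{equation}
\end{itemize}
\end{thm}

\begin{rem}
The constant $\fc$, defined in Lemma~\ref{lem:transv}, measures the contact of the critical geodesic with the defect. If $X=\omega$, the critical defect is the trivial one and $\lambda_c=0$. For the slow bond, $W=0$ and $X=Y=\omega$, part (c) then gives the form predicted in~\cite{CLST}.
\end{rem}

\section{The stationary setting}\label{sec:stat}

\subsection{Stationary solutions}

We treat the column index as time. A path is at \emph{position} $x$ at time $s$ if it uses the edge from $(s,s+x)$ to $(s+1,s+x)$. Let $\cL(s,x;s',y)$ be the maximal weight collected in the columns $(s,s']$ between two such positions, minus $4(s'-s)+2(y-x)$. Define $\cL'$ in the same way from $\omega'$. The \emph{deficiency} of a path is the amount by which its $\omega$-weight falls short of the maximum between its endpoints.

We use the Busemann functions of the model, see~\cite{FS,BCS}. For $|\theta|\le\frac12$ there is a field $h^\theta$ with
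\[
h^\theta_{s'}(y)=\max_x\big(h^\theta_s(x)+\cL(s,x;s',y)\big).
\]
The increments of $h^\theta_s$ depend on the columns up to $s$ and increase with $\theta$. They have the form $J_x-2$, with $J_x$ i.i.d.\ exponential of mean $2+\theta$. Rotating the plane gives backward solutions $\hat h^\theta$ of mean slope $\theta$, which depend on the later columns. We write $h=h^0$, $\hat h=\hat h^0$ and $S_s=h_s+\hat h_s$. Then $S_s$ is a random walk with step density $\frac14e^{-|z|/2}$. Two further facts are needed.

\emph{Queues}~\cite{FS}. For $\theta<\theta'$, the variables $J$ of $h^\theta_s$ and $J'$ of $h^{\theta'}_s$ can be realized as
\begin{equation}\label{eq:queue}
J'_x=J_x+(A_x-U_{x-1})^+,\qquad U_x=J_x+(U_{x-1}-A_x)^+ .
\end{equation}
Here $A$ is a copy of $J'$ independent of $J$, and the stationary sojourn time $U_x$ is exponential with rate of order $\theta'-\theta$. In particular, $(J'_x)_{x\le z}$ and $(J_x)_{x>z}$ are independent. By Burke's theorem we also have
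\begin{equation}\label{eq:rev}
J_x=J'_x\wedge U_x,\qquad U_{x-1}=A'_x+(U_x-J'_x)^+,
\end{equation}
where $A'$ is a copy of $J$ independent of $J'$.

\emph{Duality}~\cite{BCS}. There are i.i.d.\ exponential dual weights, with kernel $\check\cL$, such that
\begin{equation}\label{eq:dual}
-h_s(x)=\max_y\big(\check\cL(s,x;s',y)-h_{s'}(y)\big).
\end{equation}
The dual weights before time $s'$ are independent of $h_{s'}$. Dual geodesics, shifted by $(\frac12,\frac12)$, do not cross the backward geodesics of $h$. The field $h$ determines $\omega$, and the same facts hold for $\hat h$.

Let $\mathcal F_{s,L}$ be generated by the increments of $h_s$ and $\hat h_s$ in $[-L,L]$, the dual weights of $h$ before $s$ and of $\hat h$ after $s$, and the extra randomness used to build $\omega'$ from $\omega$.

The next two lemmas are proved in Appendix~\ref{app:std}.

\begin{lem}\label{lem:std}
Let $t\ge1$ and $K\ge2$. Outside an event of probability $Ce^{-K^c}$, the following hold for all $0\le s\le s'\le t$ and $|x|\wedge|y|\le Kt^{2/3}$.
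\begin{itemize}
\item[(i)] $|h_{s'}(y)-h_s(x)|\le Kt^{1/3}+\frac1{16}t^{-1/3}|x-y|$.
\item[(ii)] $\cL(s,x;s',y)\le Kt^{1/3}-\frac14t^{-1/3}|x-y|$.
\item[(iii)] $\cL(s,0;s',0)\ge-Kt^{1/3}$, even for paths kept at non-negative positions. If $t\ge K^C$, $s'-s\ge t/2$ and $|x|,|y|\le Kt^{2/3}$, then $\cL(s,x;s',y)\ge-K^3t^{1/3}$.
\item[(iv)] (Sandwich.) Let $\theta=K^Ct^{-1/3}\le\frac12$. Let $f$ be the evolution to time $t$ of a function within $Kt^{1/3}$ of $h_0$, or the passage time to time $t$ from a point of $[-Ct,0]\times[-Kt^{2/3},Kt^{2/3}]$. On $[-Kt^{2/3},Kt^{2/3}]$, the increments of $f$ lie between those of $h^{-\theta}_t$ and $h^\theta_t$.
\end{itemize}
For $1\le r\le t^{2/3}$ and $t\ge K^C$, outside an event of probability $Cr^{-1}t^{2/3}e^{-K^c}$,
\begin{equation}\label{eq:holder}
\cL(0,x;t,y)\le\cL(0,0;t,0)+K^C(r+|x|+|y|)^{1/2}\quad\text{for all }x,y .
\end{equation}
\end{lem}

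By (i) and (ii), a path which realizes $h$ up to $Kt^{1/3}$ moves by at most $CKt^{2/3}$ in time $t$. The same holds for $\hat h$ and for the duals. We use this constantly.

\begin{lem}\label{lem:visits}
(a) Fix $K$ and $0<\sigma<1$. The geodesics from $\{0\}\times[-Kt^{2/3},Kt^{2/3}]$ to $\{t\}\times[-Kt^{2/3},Kt^{2/3}]$ use a number of positions at time $\sigma t$ which is tight as $t\to\infty$.

(b) Consider $n\ge2$ consecutive time blocks of length $\tau\ge Cn$. The maximal number of blocks in which one path of deficiency at most $\tau^{1/3}$ meets $\{|x|\le\tau^{2/3}\}$ has size $n^{1/3}\log^Cn$.
\end{lem}

\subsection{A priori bounds}

For an interval $I$ of columns, define $e_I$ as $e_N$ but with endpoints in these columns. The \emph{distance} on $I$ between two perturbed models is defined likewise. It increases with $I$ and is subadditive in $I$. To bound it, it suffices to take endpoints in the strip that carries the perturbations: cut the optimal path at its first and last visit there.

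\begin{lem}\label{lem:tail}
Let $\xi_I\ge0$ depend only on the columns in $I$, and be increasing and subadditive in $I$. Then $\Pb\big(\xi_I>k(2\E\xi_I+\max_{s\in I}\xi_{\{s\}})\big)\le2^{-k}$ for $k=1,2,\dots$
\end{lem}
\begin{proof}
Cut $I$ from left to right each time the value on the current piece exceeds $2\E\xi_I$. Given the earlier cuts, a further one occurs with probability at most $\frac12$.
\end{proof}

In particular $e_t$ has size $\E e_t+\log^C(2t)$.

\begin{lem}\label{lem:apriori}
We have $0\le Ft\le\E e_t\le Ft+Ct^{1/3}$.
\end{lem}
\begin{proof}
Let $u,v$ lie in the strip, $n\le t$ columns apart. By Lemma~\ref{lem:std}, $T(u,v)=4n$ up to an error of size $t^{1/3}$. Using paths which leave the strip at once, $T'(u,v)\ge4n$ up to such an error. Both errors are uniform in $u,v$. This bounds $T-T'$ and gives $F\ge0$.

Extending a path from $u$ to $v$ to the two ends of the slab shows that $\sup(T'-T)\le\cL'(0,0;t,0)$, up to an error of size $t^{1/3}$. By superadditivity $\E\cL'(0,0;t,0)\le Ft$. Finally, $Ft\le\E e_t$ by subadditivity of $e$.
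\end{proof}

\subsection{Capacity and the running coupling}

Let $V(z)=1+z^+/2$. This function is harmonic for the walk $S_s$ killed on leaving the positive half-line. Fix $s$ and $L$, and put
\begin{equation}
M=\max_{|x|\le L}S_s(x),\qquad\cV(z)=V(z-S_s(L))\,V(z-S_s(-L)).
\end{equation}
For a fixed level $z$, measured from $S_s(0)$, the process $\mathbf 1_{M\le z}\cV(z)$ is a martingale in $L$.

Let $\pi_{s,x}$ be the union of the backward geodesic of $h$ and the forward geodesic of $\hat h$ from $(s,x)$. Let $\pi$ be this path at the maximizer of $S_s$ on $[-L,L]$. For a functional $\Xi$ of the path and the environment, set
\begin{equation}
\bE_{s,L}[\Xi]=\E[\Xi(\pi)\cV(M)].
\end{equation}
Each event $\{\pi(s)=x\}$ with $|x|\le L$ has mass one. On it, $M-S_s$ is the walk conditioned to stay positive on both sides of $x$, up to the ends of the window.

We call $\Xi$ \emph{local} at scale $t$ with size $A$ if two conditions hold. First, $\sup_x|\Xi(\pi_{s,x})|$ has size $A$. Second, for each $K$, outside an event of probability $Ce^{-K^c}$, the map $x\mapsto\Xi(\pi_{s,x})$ agrees with an $\mathcal F_{s,Kt^{2/3}}$-measurable function vanishing for $|x|>Kt^{2/3}$. The main example is the \emph{pinned gain} on $I=(a,b]$,
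\begin{equation}
D_I(\pi)=(\cL'-\cL)(a,\pi(a);b,\pi(b)).
\end{equation}
It is local as soon as $e_I$ has size $O(t^{1/3})$. Indeed, the perturbed geodesic has deficiency at most $2e_I$, so it stays near $\pi$. The nearby weights can be recovered from~\eqref{eq:dual} with the maximum restricted to the window. The other functionals below are local for the same reason.

We also need the gain with free ends. Switch on the defect in the columns $I$ only, and let $h'$ and $\hat h'$ be the perturbed solutions. They agree with $h$ before $I$ and with $\hat h$ after $I$. Put
\begin{equation}
M'=\max_{|x|\le L}(h'_s+\hat h'_s)(x),\qquad\Gamma(I)=\int_M^{M'}\cV(z)\,dz .
\end{equation}

\begin{lem}\label{lem:local}
Let $\Xi$ be local at scale $t$ with size $A$. Then $\bE[\Xi]=\lim_{L\to\infty}\bE_{s,L}[\Xi]$ exists, does not depend on $s$, and is invariant under translations. It is $O(At^{2/3})$, and for $L=Kt^{2/3}$ it differs from $\bE_{s,L}[\Xi]$ by at most $CAt^{2/3}e^{-K^c}$.

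The same holds for $\E[\Gamma^1-\Gamma^2]$ and $\E|\Gamma^1-\Gamma^2|$, for two perturbations within distance of size $O(t^{1/3})$ of $\cL$. In that case $A$ is the size of their mutual distance.
\end{lem}
\begin{proof}
Replace $\Xi$ by its $\mathcal F_{s,L}$-measurable version, truncated at $KA$. By the martingale property, its value is the same for all windows containing $[-L,L]$, symmetric or not. Since $\|\cV(M)\|_2\le CL$, doubling the window changes $\bE_{s,L}[\Xi]$ by at most $CLAe^{-K^c}$. Summing over doublings gives the limit, the bounds and the spatial invariance. For $\Gamma^1-\Gamma^2$, the same argument applies to $\int(\mathbf 1_{M^2\le z}-\mathbf 1_{M^1\le z})\cV(z)dz$, with or without absolute values.

To compare the times $s$ and $s+1$, let $L\to\infty$ and $\La=\log^CL$. The integrands vanish unless $S_s\le S_s(0)+\La$ on the window, which has probability at most $\La^C/L$. The values $S_s(\pm L)$ and $S_{s+1}(\pm L)$ differ by at most $\La$. The two windows select the same optimal paths unless a maximizer lies within $\La$ of $\pm L$, and then one factor of $\cV$ is at most $\La^C$. In both cases the integrands differ by at most $\La^CL^{1/2}$, so the expectations differ by $o(1)$.
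\end{proof}

For $|I|=t$, let $p(t)=\bE[D_I]$, and define the \emph{capacity} $\Ca(t)=\lim_L\E\Gamma(I)$. For $t=2^k$ set
\begin{equation}
p_k=p(t)/t,\qquad c_k=\Ca(t)/t,\qquad G_k=t^{-1/3}\E e_t .
\end{equation}
Pinned gains are superadditive along a geodesic, so \emph{$p_k$ is non-decreasing in $k$}. Also $G_{k+1}\le2G_k$. By Lemma~\ref{lem:local}, $|p_k|+|c_k|\le C(G_k+2^{-k/4})$ while $G_k$ is bounded.

\section{Rigidity: proof of Theorem~\ref{thm:dich}}\label{sec:rig}

\begin{prop}\label{prop:rigid}
For all $A,\epsilon>0$ there are $m$ and $\delta>0$ with the following property. If $k\ge m$, $\max_{j\le k}G_j\le A$ and $p_k-p_{k-m}\le\delta$, then $G_k\le\epsilon$.
\end{prop}

\begin{proof}
Suppose not. Then there are defects and scales $t=2^k\to\infty$ with $\max_{j\le k}G_j\le A$, $G_k>\epsilon$, and $p_k-p_{k-j}\to0$ for each fixed $j$. Measure time, space and height in units of $t$, $t^{2/3}$ and $t^{1/3}$. Then $\cL$ converges locally uniformly in law to a rescaled directed landscape~\cite{DV}. In it, the geodesic between two fixed points is a.s.\ unique~\cite{DOV}.

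\emph{Step 1: a limit for the gains.} For a dyadic interval $J$, let $D_J(x,y)=\cL'-\cL$ between positions $x,y$ at the two ends of $J$. Removing the defect within time $\sigma$ of these ends changes $\cL'$ by an amount of size $\sigma^{1/3}$. The resulting kernel inherits the equicontinuity of $\cL$. So along a subsequence all the $D_J$ converge, jointly with $\cL$, to continuous functions.

\emph{Step 2: additivity.} For the geodesic $\gamma$ from $(0,x)$ to $(1,y)$, let
\[
\mathcal X_j(x,y)=D_{(0,1]}(\gamma)-\sum_{|J|=2^{-j}}D_J(\gamma)\ge0 .
\]
By assumption $\bE[\mathcal X_j]\to0$. Hence $\limsup\bE_{1,K}[\mathcal X_j]\le Ce^{-K^c}$.

Fix $x,y$ and $\rho>0$. With probability at least $1-\rho$, the kernel $\cL(0,\cdot\,;1,\cdot)$ is bounded below at $(x,y)$ by a constant. With the same probability it obeys Lemma~\ref{lem:std}(ii) everywhere, with a logarithmic correction at large distances. The walks $h_0$ and $\hat h_1$ are independent of this kernel. Require them to drop by a large constant within distance $\rho$ of $x$ and $y$ respectively. Require also that they then stay below $-|z|^{1/4}$, relative to the peak, up to distance $2K$, and grow sublinearly beyond. This has probability at least $c_\rho K^{-C}$. It forces $|\pi(0)-x|\le\rho$, $|\pi(1)-y|\le\rho$ and $\cV(M)\ge c$.

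Now let $K\to\infty$, and then $\rho\to0$. By uniqueness of geodesics, in the limit a.s.\ $\mathcal X_j(x,y)=0$ for all $j$ and all rational $x,y$.

\emph{Step 3: the gain vanishes.} Let $(x,y)$ range over the rational points of a compact rectangle which avoids the axes. For large $j$, with probability close to one, the first and last terms of the sum vanish for all these $(x,y)$. This is because, by Lemma~\ref{lem:std}(ii), touching the strip within time $2^{-j}$ costs of order $2^{j/3}$. The other terms depend only on the positions of $\gamma$ at the intermediate times. By Lemma~\ref{lem:visits}(a), these take finitely many values.

Thus the continuous function $D_{(0,1]}$ has finite range on the rectangle, and so is constant there. It is therefore constant on each open quadrant, and hence everywhere. As $x\to\infty$, $D_{(0,1]}(x,x)\to0$ in probability. So $D_{(0,1]}\equiv0$. The same argument gives $D_J\equiv0$ for every dyadic $J$.

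\emph{Step 4: conclusion.} Take an optimal path between two points of the strip and cut it at the multiples of $2^{-j}$. Remove the defect from the first two and the last two blocks that it meets. This costs at most $4\max_Je_J$, whose mean is at most $Cj^C2^{-j/3}$. By Lemma~\ref{lem:std}, the positions at the remaining cuts are tight. So the remaining gain tends to zero in probability. With Lemma~\ref{lem:tail} this gives $G_k\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dich}]
If $F=0$, then $G_k$ is bounded by Lemma~\ref{lem:apriori}. So $p_k$ is bounded and monotone, and it converges. Proposition~\ref{prop:rigid} gives $G_k\to0$.
\end{proof}

\section{Small defects}\label{sec:small}

Let $g$ be small and $t$ dyadic. A defect is \emph{$(g,t)$-small} if $t\ge g^{-100}$ and $\E e_I\le g|I|^{1/3}$ whenever $g^3t\le|I|\le2t$.

We compare such a defect with a smooth one. Let $\eta$ be a negative power of $2$ with $g\le\eta^{C_1}$, where $C_1$ is a large constant. Divide time into \emph{blocks} $J$ of length $\tau=\eta t$, with midpoints $s_J$. Fix a smooth even probability density $\varphi$ on $[-1,1]$. Put $w=\tau^{2/3}$, and let $\varphi_w$ be $\varphi(\cdot/w)$ normalized to have sum one on $\Z$. In the \emph{bump model} of strength $\gamma$, where $|\gamma|\le Cg$, a path at position $x$ at a time $s_J$ collects the extra weight
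\begin{equation}
b(x)=\gamma\tau\varphi_w(x).
\end{equation}
Its optimal paths have deficiency at most $\tau^{1/3}$. By Lemma~\ref{lem:visits}(b), its distance to $\cL$ on $I$ has size $|\gamma||I|^{1/3}\log^C(1/\eta)$, for every interval $I$ of length at most $2t$ that starts or ends at a block boundary. Only such intervals are used below. So we count the bump model as small too, at the cost of a logarithmic factor in $g$.

\subsection{Stability of the maximizer}

In this subsection $\La=\log^C(1/g)$, $L$ is of order $\La t^{2/3}$, and $s$ is a block boundary. Let
\[
\cN_\delta=\{|x|\le L:S_s(x)\ge M-\delta\}.
\]
Call an edge of $\Z$ \emph{$\theta$-active} if $h^\theta_s-h^{-\theta}_s$ or $\hat h^\theta_s-\hat h^{-\theta}_s$ is not constant across it.

\begin{lem}\label{lem:active}
Let $A$ be an interval of length $r$. Let $\mathcal E$ be an event for the increments of $h_s$ and $\hat h_s$, which is increasing in the increments to the left of $A$ and decreasing in those to the right of $A$. Then, for any $K\ge2$,
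\[
\Pb(\mathcal E,\ A\text{ contains a $\theta$-active edge})\le CK\theta\sqrt r\,\Pb(\mathcal E)+Ce^{-K^c}.
\]
\end{lem}
\begin{proof}
We may assume $\theta\sqrt r\le1$. Apply~\eqref{eq:queue} to the pair $(h,h^\theta)$. If their increments differ somewhere in $A$, then $U\le CK\sqrt r$ at the left end of $A$, outside an event of probability $Ce^{-K^c}$. This condition has probability at most $CK\theta\sqrt r$. It is decreasing in the increments of $h_s$ to the left of $A$, and otherwise depends only on an independent sequence. Harris' inequality gives the bound.

For the pair $(h^{-\theta},h)$, use~\eqref{eq:rev} at the right end of $A$. The case of $\hat h$ is symmetric.
\end{proof}

\begin{lem}\label{lem:near}
Let $\delta\ge g^2t^{1/3}$ and $r\ge\delta^2$. Up to negligible terms:
\begin{itemize}
\item[(a)] $\Pb(\operatorname{diam}\cN_\delta>r)\le\La^C\delta/\sqrt r$;
\item[(b)] $\Pb(\cN_\delta\cap[-r,r]\ne\emptyset)\le\La^Cr/L$;
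\item[(c)] the convex hull of $\cN_\delta$ contains a $\theta$-active edge with probability at most $\La^C\delta\theta$.
\end{itemize}
\end{lem}
\begin{proof}
Let $r\ge\delta^2$ be dyadic. Suppose the diameter lies in $(r/2,r]$, or is at most $r$ if $r$ is the smallest such scale. Then $\cN_\delta$ lies in an interval $A=[ir,(i+2)r]\cap[-L,L]$. Outside a negligible event, three independent events occur.

On each side of $A$, the walk stays below its value at the near end of $A$ plus $\La\sqrt r$. The product of these two probabilities, summed over $i$, is at most $C\La^2$. This also proves (b).

Inside $A$, except at the smallest scale, the maxima on the two sides of one of $O(1)$ subintervals of length $r/8$ differ by at most $\delta$. The increment across that subinterval has density at most $C/\sqrt r$. So this event has probability at most $C\delta/\sqrt r$.

Summing over scales gives (a). The intersection of the three events satisfies the hypothesis of Lemma~\ref{lem:active}. So each of the $O(\log(1/g))$ scales contributes at most $\La^C\delta\theta$ to (c).
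\end{proof}

\begin{prop}\label{prop:stable}
Let a $(g,t)$-small perturbation act in a subinterval of $(s-t,s+t]$. With probability at least $1-g\La^C$, the four functions $h_s+\hat h_s$, $h'_s+\hat h_s$, $h_s+\hat h'_s$ and $h'_s+\hat h'_s$ have the same unique maximizer on $[-L,L]$.
\end{prop}
\begin{proof}
All maximizers lie in $\cN_\delta$, with $\delta=\La gt^{1/3}$. Let $\sigma_0\approx g^2t$ be dyadic. The part of the perturbation within time $\sigma_0$ of $s$ affects $h'_s$ and $\hat h'_s$ only on $|x|\le\La^C\sigma_0^{2/3}$. By Lemma~\ref{lem:near}(b), we may delete this part at a cost of $g^{4/3}\La^C$ in probability.

For dyadic $\sigma\in[\sigma_0,2t]$, let $h^{(\sigma)}$ be the profile at time $s$ when only the columns up to $s-\sigma$ are perturbed. Then $|h'_s-h^{(\sigma)}|\le\La g\sigma^{1/3}$. Since $\delta\le\sigma^{1/3}$, the sandwich applies to $h^{(\sigma)}$ with $\theta_\sigma=\La^C\sigma^{-1/3}$. Thus $h^{(\sigma)}-h_s$ is constant across every edge that is not $\theta_\sigma$-active. The same holds for $\hat h$.

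Let $H$ be the convex hull of all the maximizers. If $H$ has no $\theta_{\sigma_0}$-active edge, the four functions differ by constants on $H$, and $H$ is a point. Otherwise let $\sigma\le t$ be the largest scale for which $H$ has a $\theta_\sigma$-active edge. Then $h^{(2\sigma)}-h_s$ and its backward analogue are constant on $H$. So the maximizers lie in $\cN_{\delta_\sigma}$, with $\delta_\sigma=C\La g\sigma^{1/3}$. By Lemma~\ref{lem:near}(c), this has probability at most $\La^C\sum_\sigma\delta_\sigma\theta_\sigma\le g\La^C$.
\end{proof}

The \emph{interaction} of two adjacent intervals of length $t$ is
\begin{equation}
\Int=\lim_{L\to\infty}\E\big[\Gamma((-t,t])-\Gamma((-t,0])-\Gamma((0,t])\big].
\end{equation}
For a defect and $t=2^k$, it equals $2t(c_{k+1}-c_k)$.

\begin{cor}\label{cor:small}
Let $I\subset(s-t,s+t]$ be an interval made of blocks.
\begin{itemize}
\item[(a)] For a $(g,t)$-small defect, $\E|\Gamma(I)-\cV(M)\sum_{J\subset I}D_J(\pi)|\le\eta^{-1}g^2\La^Ct$.
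\item[(b)] For the bump model, $\Gamma(I)-\cV(M)\sum_{J\subset I}b(\pi(s_J))$ is at most $g^{1.4}t$ in $L^1$ and $g^{1.2}t$ in $L^2$.
\item[(c)] If two $(g,t)$-small perturbations are at distance of size $\mathsf e$ on $(-t,t]$, then $|\Int^1-\Int^2|\le g\La^Ct^{2/3}\mathsf e$.
\end{itemize}
\end{cor}
\begin{proof}
(a) Apply Proposition~\ref{prop:stable} at time $s$, and at the other block boundaries with the window $L/2$. If $|\pi(s)|>L/4$, both terms vanish. Otherwise $\pi$ and the perturbed optimal path are the maximizers at each block boundary, so they meet there. Hence $M'-M=\sum_JD_J(\pi)$. Replacing $\cV(z)$ by $\cV(M)$ costs $g^2\La^Ct$. The exceptional event has probability at most $\eta^{-1}g\La^C$, and on it both terms are at most $g\La^Ct$.

(b) The perturbed optimal path loses at most $\delta=Cg\eta^{-1}t^{1/3}$ in $\omega$-weight. Use Lemma~\ref{lem:near}(a) at time $s$ and at the times $s_J$, with windows as in (a). Outside an event of probability $g^{1/2}\eta^{-C}\La^C$, either both paths avoid the bumps or they are within $gt^{2/3}$ of each other at these times. Their rewards then differ by at most $\eta^{-C}g^2t^{1/3}$.

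(c) Take $s=0$. Suppose Proposition~\ref{prop:stable} holds for both perturbations, with maximizer $x$. The integrand of $\Int$ is then $\int_0^{a}\int_0^{\hat a}\cV'(M+u+v)\,du\,dv$, where $a=(h'_0-h_0)(x)$ and $\hat a=(\hat h'_0-\hat h_0)(x)$. So the two integrands differ by at most $\La^Ct^{1/3}\cdot gt^{1/3}\cdot\mathsf e$. Otherwise they differ by at most $\La^Ct^{2/3}\mathsf e$, and this case has probability at most $g\La^C$.
\end{proof}

\subsection{Homogenization}

We first pass from stationary boundary conditions to arbitrary ones. Write $\mathsf d_I=\lim_L\E|\Gamma^1(I)-\Gamma^2(I)|$ for two perturbations $\cL^1,\cL^2$.

\begin{lem}\label{lem:highway}
Let $n$ be large, $t\ge n^C$, $\sigma=t/n$ and $g\le1/n$. Let $\cL^1,\cL^2$ be supported in $|x|\le\sigma^{2/3}$. Suppose their distances to $\cL$ have size $g|I|^{1/3}$ on all intervals $I\subset(0,t]$ with endpoints in $\sigma\Z$. Then their mutual distance on $(0,t]$ has mean at most
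\[
n^{-1/4}gt^{1/3}+\exp(\log^Cn)\,t^{-2/3}\max_I\mathsf d_I .
\]
\end{lem}
\begin{proof}
Take $\La=\log^Cn$ and $L=nt^{2/3}$. Measure space and height in units of $\sigma^{2/3}$ and $\sigma^{1/3}$. Outside a negligible event, $|\cL^i-\cL|\le1$.

Let $u,v$ be points of the strip which maximize $\cL^1-\cL^2$; the other sign is symmetric. Choose $a\in\sigma\Z$ between $\sigma$ and $2\sigma$ after $u$, and $b\in\sigma\Z$ between $\sigma$ and $2\sigma$ before $v$. Removing both perturbations outside $(a,b]$ costs at most $\La g$, which fits in the first term. This also covers the case $a\ge b$. It remains to bound $(\mathcal T^1-\mathcal T^2)^+$, where
\[
\mathcal T^i=\max_{x,y}\big[\cL(u;a,x)+\cL^i(a,x;b,y)+\cL(b,y;v)\big].
\]
There are at most $n^2$ pairs $(a,b)$, so we fix one. Let $(x_0,y_0)$ be a maximizer for $i=1$. Compare it with $(0,0)$, using Lemma~\ref{lem:std}(ii),(iii) and~\eqref{eq:holder}. This gives $|x_0|,|y_0|\le\ell=\La^C$ and $\cL(a,x_0;b,y_0)\ge\cL(a,0;b,0)-\La^C$.

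For each site $z\in[-\ell,\ell]$, define a walk $f^z$ peaked at $z$, with $\theta$ a large power of $\La$:
\begin{itemize}
\item on $[-2\ell,z]$ it has the increments of $h^\theta_a$, and on $[z,2\ell]$ those of $h^{-\theta}_a$;
\item for $2\ell<|x|\le2L$ it has fresh exponential increments with slope $-\theta\operatorname{sgn}(x)|x|^{-1/2}$;
\item beyond $2L$ it has fresh increments with no drift.
\end{itemize}
By~\eqref{eq:queue} these increments are independent. So $f^z$ has an explicit density with respect to $h_a$. The sum of the squared drifts is at most $\La^C$. Hence, outside a negligible event, this density evaluated at $f^z$ is at most $e^{\La^C}$ for all $z$. Define $\hat f^z$ at time $b$ in the same way.

Normalize $f^{x_0}(x_0)=\cL(u;a,x_0)$ and $\hat f^{y_0}(y_0)=\cL(b,y_0;v)$. By the sandwich, $f^{x_0}\le\cL(u;a,\cdot)$ and $\hat f^{y_0}\le\cL(b,\cdot\,;v)$ on $[-2\ell,2\ell]$. Consider
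\[
f^{x_0}(x)+\cL^i(a,x;b,y)+\hat f^{y_0}(y),\qquad x\in\Z,\ |y|\le L .
\]
Pairs outside $[-2\ell,2\ell]^2$ are far from optimal. This follows from~\eqref{eq:holder} for $|x|\le2L$, and from Lemma~\ref{lem:std}(ii) beyond. So for $i=1$ the maximum is $\mathcal T^1$, attained at $(x_0,y_0)$. For $i=2$ it is at most $\mathcal T^2$. The values at $y=\pm L$ are lower than both maxima by at least $n^{1/3}$.

Return to the original units, and compute $\Gamma^i$ at time $b$ with $f^{x_0},\hat f^{y_0}$ in place of $h_a,\hat h_b$. We have shown that $|\Gamma^1-\Gamma^2|\ge ct^{2/3}(\mathcal T^1-\mathcal T^2)^+$.

For each possible value of $(x_0,y_0)$, change measure back to $(h_a,\hat h_b)$, at a cost of $e^{2\La^C}$. The maximizer is a.s.\ unique, so the sum over these values is at most $e^{2\La^C}\E|\Gamma^1-\Gamma^2|$. Lemma~\ref{lem:local} replaces the last expectation by $\mathsf d_I$, up to $Cgte^{-n^c}$.
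\end{proof}

Next comes a law of large numbers along the geodesic.

\begin{lem}\label{lem:lln}
Let $t\ge\eta^{-C}$, and suppose that $e_\tau$ has size $g'\tau^{1/3}$, with $g'\le1$. Take $\gamma=p(\tau)/\tau$, and put $X_J=D_J(\pi)-b(\pi(s_J))$. Then $\bE|\sum_{J\subset I}X_J|\le C\eta^cg't$ for every interval $I\subset(0,t]$ made of blocks.
\end{lem}
\begin{proof}
Take $\La=\log^C(1/\eta)$ and $L=\La t^{2/3}$. By Lemma~\ref{lem:local} and Cauchy--Schwarz, it suffices to bound $\bE(\sum X_J)^2$ by $C\eta^cg'^2t^{4/3}$. We have $\bE X_J=0$ and $\bE|X_J|\le Cg'\tau$. By Lemma~\ref{lem:visits}(b), outside a negligible event, the sum of $|X_J|$ over an interval of length $\sigma\ge\tau$ is at most $\La^Cg'\sigma^{1/3}$.

Put $\sigma=\eta^{1/2}t$. Pairs of blocks at distance at most $\sigma$ then contribute at most $\La^C\eta^{1/6}g'^2t^{4/3}$. Now fix $J$, starting at time $s$, and let $Y$ be the sum of the $X_{J'}$ that end before $s-\sigma$. It remains to show
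\begin{equation}\label{eq:decor}
|\bE_{s,L}[X_JY]|\le\La^C\eta^c\,g'^2\tau t^{1/3}.
\end{equation}
Set $\ell_0=\La\tau^{2/3}$, $\ell_1=\eta^{-1/9}\tau^{2/3}$ and $\ell_2=\eta^{-2/9}\tau^{2/3}$. Let $\mathbf Q$ be $\bE_{s,L}$ restricted to $|\pi(s)|\le\ell_0$ and normalized. By locality, $X_J$ vanishes off this event. On it, $X_J$ is a function of the \emph{inner data}: $\pi(s)$, the increments of $\hat h_s$ in $[-\ell_0,\ell_0]$, and the generators of $\mathcal F_{s,L}$ attached to the columns after $s$.

We claim that $Y$ is nearly a function of the \emph{outer data}. These are the restriction of $h_s$ to $|x|\ge\ell_2$, up to one additive constant, and the generators attached to the earlier columns. Let $\theta=\La^C\sigma^{-1/3}$. By Lemma~\ref{lem:active}, the interval $[-\ell_2,\ell_2]$ has no $\theta$-active edge, except with $\mathbf Q$-probability $\La^C\eta^{1/18}$.

In that case the backward geodesics from $\pm\ell_2$ have met by time $s-\sigma$. For otherwise a small change of $h_{s-\sigma}$ at one point would change $h_s(\ell_2)-h_s(-\ell_2)$, contradicting the sandwich. So no dual geodesic from before time $s-\sigma$ ends inside this interval. By~\eqref{eq:dual}, the outer data then determine the weights before $s-\sigma$. They also determine $\pi(s-\sigma)$, which separates the dual geodesics ending on the left from those ending on the right. This proves the claim.

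It remains to show that, under $\mathbf Q$, the inner and outer data are within total variation $\La^C\eta^{1/18}$ of being independent. Take two samples with independent inner data.

On each side, $2+M-S_s$ is a three-dimensional Bessel process reflected at $2$ and observed at Poisson times. To see this, note that $u(z)=\int_0^\infty\frac14e^{-|z-z'|/2}f(z')dz'$ solves $u-4u''=f$ with $u'(0)=u(0)/2$, and conjugate by $V$. Use the same Poisson times and the mirror coupling for the two samples. The drift only brings them closer. So they merge before distance $\ell_1$, except with probability $\La^C(\ell_0/\ell_1)^{1/2}$.

An increment of $h_s$ equals $\xi^++\mu-2$, where $\xi$ is the increment of $S_s$. The variables $\mu$ are i.i.d.\ exponential and independent of $S_s$, also under $\mathbf Q$. We use the same $\mu$ beyond $\ell_2$. The two values of $h_s(\ell_1)-h_s(-\ell_1)$ differ by at most $\La\sqrt{\ell_1}$. This difference is absorbed by the Gamma variable $\sum_{\ell_1<|x|\le\ell_2}\mu_x$, except with probability $\La^C(\ell_1/\ell_2)^{1/2}$. The outer data then agree. Since $\bE X_J=0$, this proves~\eqref{eq:decor}.
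\end{proof}

\begin{prop}\label{prop:hom}
Let $\eta$ be small and $\varrho(\eta)=\exp(-\log^c(1/\eta))$. Consider a $(g,t)$-small defect with $\E e_I\le g'|I|^{1/3}$ for $\tau\le|I|\le t$, where $t^{-1/100}\le g'\le g$. Its distance on $(0,t]$ to the bump model of strength $p(\tau)/\tau$ has mean at most $(\varrho(\eta)g'+g^{4/3})t^{1/3}$.
\end{prop}
\begin{proof}
Corollary~\ref{cor:small}(a),(b) and Lemma~\ref{lem:lln} give $\mathsf d_I\le C(\eta^cg'+g^{1.4})t$. Apply Lemma~\ref{lem:highway}, with $g'\log^C(1/\eta)$ in place of $g$ and a dyadic $n\approx\exp(\log^{c'}(1/\eta))$. For small $c'$, the factor $\exp(\log^Cn)$ is below any power of $1/\eta$, while $n$ exceeds any power of $\log(1/\eta)$.
\end{proof}

\section{The flow: proof of Theorem~\ref{thm:trans}}\label{sec:flow}

\subsection{One running coupling}

Fix a small $\eta_0$ with $\varrho(\eta_0)\le1/100$. Then fix $\zeta\le10^{-3}$ with $\eta_0^{-\zeta}\le2$, and define the envelope
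\begin{equation}
g_k=\max\Big(2^{-\zeta k},\ \max_{j\le k}2^{-\zeta(k-j)}G_j\Big).
\end{equation}

\begin{prop}\label{prop:crude}
There are $g_*>0$ and $C_*$ such that, whenever $g_{k-1}\le g_*$,
\begin{equation}\label{eq:crude}
|c_k-p_k|+|p_k-p_{k-1}|\le g_k^{3/2},\qquad g_k\le\max\big(2^{-\zeta}g_{k-1},\,C_*|p_k|\big).
\end{equation}
\end{prop}
\begin{proof}
We have $g_k\le2g_{k-1}$, and the defect is $(g_k^{0.9},2^k)$-small. Corollary~\ref{cor:small}(a) gives $|c_k-p_{k-j}|\le g_k^{1.7}$ for $2^{-j}\ge\eta_0$. This implies the first bound.

Apply Proposition~\ref{prop:hom} with $\eta=\eta_0$ and $g'=4g_k$. The bump model is trivially within $C\eta_0^{-1}|\gamma|t^{1/3}$ of $\cL$. So $G_k\le\frac14g_k+C|p_k|$. Since $g_k=\max(2^{-\zeta}g_{k-1},G_k)$, the second bound follows.
\end{proof}

Say that the defect is \emph{in the cone $\mathcal C_\pm$ at step $k$} if
\[
g_k<\pm2C_*p_k<g_* .
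\]
We may decrease $g_*$ as needed. Then~\eqref{eq:crude} and the monotonicity of $p_k$ show that $\mathcal C_-$ is never left. They also show that $\mathcal C_+$ is left only when $2C_*p_k$ reaches $g_*$. A defect that enters $\mathcal C_-$ is called \emph{subcritical}; it does not pin, by Lemma~\ref{lem:apriori}.

Suppose a defect does not pin. By Theorem~\ref{thm:dich}, $g_k\to0$ and $p_k\uparrow0$. If it is not subcritical, then $g_k\ge2C_*|p_k|$ for large $k$, and~\eqref{eq:crude} gives $g_k\le C2^{-\zeta k}$. We then call it \emph{critical}.

Subcriticality is a set of strict inequalities on finitely many scales. So it persists under $L^1$-small changes of the defect that keep a uniform tail bound.

We will use the \emph{test defects} $\omega'_{i,i}=\omega_{i,i}+\lambda$ with $\lambda>0$. Let $g$ be small and $t=2^k\ge g^{-2/\zeta}$. Since $p_k$ is continuous in $\lambda$ and $p_k\ge p_0\ge\lambda$, we can choose $\lambda\le g$ with $p_k=g$. Iterating~\eqref{eq:crude} from a fixed large scale shows that this defect is $(Cg,t)$-small.

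\subsection{The second-order term}

\begin{prop}\label{prop:second}
Let $\beta=\frac{\kappa\log2}{16}$ and fix $A$. Suppose a defect is $(A|p_k|,2^k)$-small and $2^k\ge|p_k|^{-C}$. Then
\begin{equation}
c_{k+1}-c_k=(\beta+o(1))\,p_k^2\qquad\text{uniformly as }p_k\to0 .
\end{equation}
\end{prop}
\begin{proof}
Let $t=2^k$ and $g=A|p_k|$. Take $|p_k|^{2c_0}\le\eta\le|p_k|^{c_0}$ with $c_0$ small, and $\gamma=p(\tau)/\tau$. By Corollary~\ref{cor:small}(a), $\gamma=p_k+O(g^{3/2})$. By Proposition~\ref{prop:hom}, Lemma~\ref{lem:tail} and Corollary~\ref{cor:small}(c), replacing the defect by the bump model changes $\Int$ by at most $C\varrho(\eta)^{1/2}g^2t$.

\emph{Step 1: the interaction of the bump model.} Work at time $0$ with $L=\La t^{2/3}$ and $\La=\log^C(1/g)$. Let
\[
\Phi(f)=\int_{(f(L)+f(-L))/2}^{\max_{[-L,L]}f}V(z-f(L))\,V(z-f(-L))\,dz .
\]
Outside a negligible event, $\Gamma=\Phi(h'_0+\hat h'_0)-\Phi(h_0+\hat h_0)$.

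For a block $J\subset(-t,0]$, evolve a function $f$ from time $s_J$ to time $0$ with the later bumps, and call the result $f_0$. Put $\Psi_J(f)=\Phi(f_0+\hat h'_0)-\Phi(f_0+\hat h_0)$. This depends only on the increments of $f$. Telescoping over the bumps gives, up to a negligible error,
\[
\Int=\sum_{J\subset(-t,0]}\E\big[\Psi_J(h_{s_J}+b)-\Psi_J(h_{s_J})\big].
\]
Multiply the uncentered increments of $h_{s_J}$ by $1+\nabla b/2$, and note that $\|\nabla b\|_2\le Cg$. The resulting function differs from $h_{s_J}+b$ by an amount of size $g$. This changes $\Psi_J$ by at most $g\La^Ct^{2/3}$. Its density with respect to $h_{s_J}$ is
\[
1+\gamma\tau Z_J+O_{L^2}(g^2),\qquad Z_J=\tfrac14\sum_x\nabla\varphi_w(x)\nabla h_{s_J}(x).
\]
By Corollary~\ref{cor:small}(b), $\Psi_J(h_{s_J})=\cV(M)\sum_{J'\subset(0,t]}b(\pi(s_{J'}))+O_{L^2}(g^{1.2}t)$. Therefore
\begin{equation}\label{eq:B}
c_{k+1}-c_k=p_k^2\big(B_t(\eta)+O(\varrho(\eta)^{1/2})\big),\qquad B_t(\eta)=\frac{\tau^2}{2t}\sum_{J,J'}\bE\big[Z_J\,\varphi_w(\pi(s_{J'}))\big].
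\end{equation}
The quantity $B_t(\eta)$ does not involve the defect. Apply~\eqref{eq:B} to one test defect, with both $\eta$ and $\eta/2$. This gives
\begin{equation}\label{eq:cauchy}
|B_t(\eta)-B_t(\eta/2)|\le C\varrho(\eta)^{1/2}\qquad\text{for }t\ge\eta^{-C}.
\end{equation}
These bounds are summable over dyadic $\eta$. So it remains to compute the limit as $t\to\infty$ and then $\eta\to0$.

\emph{Step 2: smoothness of $\fm$.} By stationarity of $\mathcal A$,
\[
\fm(x)+x^2=\E\max_y\big(R(y)+B(y)+2xy+\mathcal A(y)-y^2\big).
\]
Let $m_K$ be this maximum at $x=0$, restricted to $|y|\le K$, with $m_{-1}=0$. By the Cameron--Martin formula, the right side equals
\[
\sum_{K\ge0}\E\big[(m_K-m_{K-1})\,e^{2x(B(K)-B(-K))-4x^2K}\big].
\]
Since $\|m_K-m_{K-1}\|_2\le Ce^{-cK^2}$, the series defines an entire function of $x$.

\emph{Step 3: the limit.} Fix $\eta$. Evaluate each term of $B_t(\eta)$ at time $s_{J'}$, with a window $Kt^{2/3}$. By Lemma~\ref{lem:local} the error tends to zero as $K\to\infty$, uniformly in $t$. Summation by parts gives $Z_J=\frac14\sum_y\Delta\varphi_w(y)\,(-h_{s_J}(y))$. By~\eqref{eq:dual}, $-h_{s_J}$ is the evolution of $-h_{s_{J'}}$ through independent weights, for a time $u=s_{J'}-s_J$.

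Rescale space by $2^{5/3}u^{2/3}$ and height by $2^{4/3}u^{1/3}$. Then $\check\cL$ converges to the Airy sheet~\cite{DV}, whose sections are $\mathcal A(y-x)-(y-x)^2$ in law. The walks $S/2$ and $(h-\hat h)/2$ converge to independent standard Brownian motions. The variables $Z_J$ and $\cV(M)$ have bounded moments in these units, so we may pass to the limit.

Under the weight $\cV(M)$, the maximizer is uniformly distributed. Seen from it, $-S/2$ is a three-dimensional Bessel process on each side~\cite{Im}. So, as $K\to\infty$, $-h_{s_{J'}}$ seen from $\pi(s_{J'})$ becomes $R+B$. The mean of $-h_{s_J}$ at displacement $y$ thus becomes $2^{4/3}u^{1/3}\fm(2^{-5/3}u^{-2/3}y)$. Its second derivative in $y$ is $\fm''/(4u)$. With $u_{ij}=(i+j-1)\eta$, we obtain
\[
\lim_{t\to\infty}B_t(\eta)=\frac{\eta^2}{32}\sum_{i,j=1}^{1/\eta}\frac1{u_{ij}}\int(\varphi*\varphi)(z)\,\fm''\big(2^{-5/3}(\eta/u_{ij})^{2/3}z\big)\,dz .
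\]
As $\eta\to0$ this tends to $\frac\kappa{32}\int_0^1\!\int_0^1\frac{du\,dv}{u+v}=\beta$.
\end{proof}

Appendix~\ref{app:pos} shows that $\beta>0$. For a subcritical defect, $G_k$ is bounded, so $p_k\to0$. By~\eqref{eq:crude}, $|p_k|\ge ck^{-2}$ and $p_{k+1}/p_k=1+O(|p_k|^{1/2})$. So Proposition~\ref{prop:second} applies for large $k$, and $1/c_k$ decreases by $\beta+o(1)$ at each step. Hence
\begin{equation}\label{eq:sub}
p_k\sim c_k\sim-\frac1{\beta k},\qquad G_k\asymp\frac1k\qquad\text{for every subcritical defect.}
\end{equation}

\subsection{Crossing the critical point}\label{sec:trans}

We return to the family $X+\lambda Y$; constants may now depend on it. The function $c_k(\lambda)$ is non-decreasing and convex, because $M'$ is and $\cV$ is non-decreasing.

\begin{lem}\label{lem:transv}
Suppose that the defect is critical at $\lambda_*$. Then the one-sided derivatives $\fc_k^\pm$ of $c_k$ at $\lambda_*$ converge exponentially fast to limits $\fc^+\ge\fc^-\ge0$.

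Suppose $\fc^\pm>0$, and let $\lambda=\lambda_*\pm\delta$ with $\delta$ small. Then the defect is in $\mathcal C_\pm$ at step $k_1=2\zeta^{-1}\log_2(1/\delta)$, and $p_{k_1}=\pm(1+o(1))\fc^\pm\delta$.
\end{lem}
\begin{proof}
Let $\mathsf N_t$ be the largest sum of $Y$ along a geodesic, for the parameter $\lambda$ or $\lambda_*$, inside $t$ consecutive columns. The two models are at distance at most $\delta\mathsf N_t$, and Lemma~\ref{lem:tail} applies to $\mathsf N$.

Fix a large dyadic $n$. Suppose $t$ is large and both models satisfy $\E e_t\le t^{1/3}/n$. With probability at least $1-n^{-10}$, all these geodesics have deficiency at most $(t/n)^{1/3}$. Lemma~\ref{lem:visits}(b) then gives
\[
\E\mathsf N_t\le n^{1/3}\log^Cn\,\big(\E\mathsf N_{t/n}+\log^Ct\big).
\]
Put $\zeta'=\zeta/100$ and choose $n$ with $\log^Cn\le n^{\zeta'}/2$. By induction on $k\le k_1$, with $t=2^k$,
\begin{equation}\label{eq:lip}
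\E\mathsf N_t\le Ct^{1/3+\zeta'},\qquad g_k(\lambda)\le C\big(t^{-\zeta}+\delta t^{\zeta'}\big).
\end{equation}
The second bound keeps the hypothesis on $\E e_t$ valid, because $\delta\le t^{-\zeta/2}$. It also shows that both models are $(t^{-0.4\zeta},t)$-small for large $k\le k_1$.

Let $d_k=c_k(\lambda)-c_k(\lambda_*)$. Corollary~\ref{cor:small}(c) gives $|d_{k+1}-d_k|\le C\delta\,2^{-\zeta k/4}$ for large $k\le k_1$. Letting $\delta\to0$ at fixed $k$ proves the convergence of $\fc_k^\pm$. It follows that $d_k=\pm(\fc^\pm+o(1))\delta$, uniformly for $0.6k_1\le k\le k_1$.

In this range $|c_k(\lambda_*)|\le C\delta^{1.2}$ and $g_k(\lambda)\le\delta^{0.9}$. By~\eqref{eq:crude}, $p_k=\pm(\fc^\pm+o(1))\delta$. Iterating the second bound in~\eqref{eq:crude} across the range gives $g_{k_1}\le(1+o(1))C_*|p_{k_1}|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:trans}}

\emph{The threshold.} Consider first the family $\omega+\lambda$ in the strip. It is critical at $\lambda=0$. There $\fc_k^\pm$ is the $\bE$-mean number of strip vertices of $\pi$ per column, which is at least $1$. By Lemma~\ref{lem:transv}, $\omega-\epsilon$ is subcritical for some $\epsilon>0$.

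Now take a general family. As $\lambda\to-\infty$, the defect $\max(X+\lambda Y,\omega-\epsilon)$ converges to $\omega-\epsilon$ with a uniform tail bound. So it is subcritical for some $\lambda_0$. It dominates $X+\lambda_0Y$. Hence $F(\lambda_0)=0$ and, by~\eqref{eq:sub}, $c_k(\lambda_0)\le-c/k$ for large $k$.

The function $F$ is convex, non-decreasing, and positive for large $\lambda$. So $\lambda_c$ is finite and $F(\lambda_c)=0$.

\emph{Part (b).} If the defect were subcritical at $\lambda_c$, it would be so for slightly larger $\lambda$, where it pins. So it is critical, and $\E e_N\le CN^{1/3-\zeta}$.

\emph{Part (a).} Apply Lemma~\ref{lem:transv} at $\lambda_c$. If $\fc^-=0$, convexity gives
\[
c_k(\lambda_0)\ge c_k(\lambda_c)-(\lambda_c-\lambda_0)\fc^-_k\ge-C2^{-ck},
\]
a contradiction. So $\fc^+\ge\fc^->0$, and the defect is subcritical for $\lambda$ slightly below $\lambda_c$. For any $\lambda<\lambda_c$, monotonicity in $\lambda$ then gives $c_k(\lambda)\le-c/k$ for large $k$. So the defect is not critical, and hence is subcritical. By~\eqref{eq:sub}, $\E e_N\asymp N^{1/3}/\log N$.

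Given two subcritical defects, apply Proposition~\ref{prop:hom} to each, with the same fixed $\eta$ and $t=2^k$. By~\eqref{eq:sub}, the two bump models have strengths that differ by $o(1/k)$. So the two defects are at mean distance at most $(C\varrho(\eta)+o(1))t^{1/3}/k$. Now let $\eta\to0$.

\emph{Part (c).} Let $\fc=\fc^+$ and $\lambda=\lambda_c+\delta$, and fix a small $g_0$. At step $k_1=O(\log(1/\delta))$ the defect is in $\mathcal C_+$, with $p_{k_1}\sim\fc\delta$. It remains in the cone until the first step $k_2$ with $p_{k_2}>g_0$.

During $C\log(1/\delta)$ further steps, $p_k$ changes by a factor $1+o(1)$, by~\eqref{eq:crude}. After that, Proposition~\ref{prop:second} applies at every step before $k_2$. So $1/c_k$ decreases by $\beta$ per step, up to an error that vanishes with $g_0$. Thus
\[
\delta k_2\to\frac1{\beta\fc}\qquad\text{as }\delta\to0\text{ and then }g_0\to0 .
\]
Since $G_{k_2-1}\le1$, Lemma~\ref{lem:apriori} gives $F\le2^{-2(k_2-1)/3}$.

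Conversely, suppose that $F\le2^{-2k/3}$ for some $k>k_2$. By Lemma~\ref{lem:apriori}, $G_j\le C$ and hence $p_j\le C$ for all $j\le k$. For $k_2\le j\le k$ we have $p_j\ge g_0$, so $G_j\ge cg_0$. By Proposition~\ref{prop:rigid}, $p_j$ increases by a fixed amount every $m$ steps, where the amount and $m$ depend only on $g_0$. So $k\le k_2+C(g_0)$.

We have shown that $\log F=-\frac23k_2\log2+O_{g_0}(1)$. Therefore
\[
\delta\log F\to-\frac{2\log2}{3\beta\fc}=-\frac{32}{3\kappa\fc}.
\]
This completes the proof of Theorem~\ref{thm:trans}.\qed

\appendix

\section{Estimates for the unperturbed model}\label{app:std}

\begin{proof}[Proof of Lemma~\ref{lem:std}]
The variable $h^\theta_s(x)-h^\theta_s(0)-\theta x$ has size $|x|^{1/2}$. For $|\theta|\le s^{-1/3}/2$, the variable $h_s^\theta(0)-h_0^\theta(0)$ has size $s^{1/3}$, by the moderate deviation bounds for stationary LPP~\cite{Bh}. Kolmogorov chaining gives (i), and the same bound for $h^\theta_s(x)-\theta x$ with $\theta=\pm t^{-1/3}/2$. Then (ii) follows from $\cL(s,x;s',y)\le h^\theta_{s'}(y)-h^\theta_s(x)$.

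By~\cite[Theorem 4.2]{BGZ}, passage times between well-separated points of an $n\times n^{2/3}$ parallelogram fall below their mean by a uniform amount of size $n^{1/3}$. This holds also for paths confined to the parallelogram. It gives the second bound in (iii). The first follows by applying it to dyadic intervals and using superadditivity.

For (iv), parts (i)--(iii) show that the paths realizing $f$ move by at most $K^{C'}t^{2/3}$ during $[0,t]$. The backward geodesics of $h^{\pm\theta}$ move by at least $\theta t$ in the direction $\pm$, except with probability $Ce^{-c\theta^3t}$~\cite{EJS}. For a suitable $C$ they therefore start on either side of these paths. The crossing lemma (see~\cite{EJS}) then orders the increments.

For $|x|,|y|\le Kt^{2/3}$, apply (iv) in each variable. Then~\eqref{eq:holder} reduces to a modulus of continuity for the walks $h^{\pm\theta}$ and $\hat h^{\pm\theta}$. For larger arguments it follows from (ii) and (iii), with a union bound over translates.
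\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:visits}]
Let $f$ and $\hat f$ be profiles at time $s$ which are sandwiched with parameter $\theta$ on a window of length at least $\theta^{-2}$ around $[a,b]$. Suppose $f+\hat f$ exceeds its value at $b$ by at most $u$ to the right of $b$, and likewise to the left of $a$. Then the same holds for $h^{-\theta}+\hat h^{-\theta}$ on the right and for $h^\theta+\hat h^\theta$ on the left. By~\eqref{eq:queue} these two events are independent. So their intersection has probability at most
\begin{equation}\label{eq:pers}
C\theta^2(u+1)^2 .
\end{equation}
Taking $a=b$ and $u=0$, and summing over the sites of the window, proves (a); see also~\cite{BHS}.

For (b), take $\La=\log^Cn$. Let $v(n')$ be the mean of the maximal number of visited blocks among $n'\le n$ consecutive ones. We may restrict to paths that start and end in $\{|x|\le\tau^{2/3}\}$. Split time into $m$ equal pieces, with $m$ a large constant. By Lemma~\ref{lem:tail}, the first two and last two pieces met by the path contribute at most $C\log m\,(v(n'/m)+1)$ in mean.

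Any other visited block $(s,s+\tau]$ is at distance at least $n'\tau/m$ from both endpoints. So the passage times from the endpoints to times $s$ and $s+\tau$ are sandwiched, with $\theta=C_m\La^C(n'\tau)^{-1/3}$. Compare the path with the best one through $(s,0)$ and $(s+\tau,0)$, using Lemma~\ref{lem:std}(ii),(iii). This shows that its position at time $s$ is at most $\ell=\La^C\tau^{2/3}$ in absolute value. By~\eqref{eq:pers}, with $[a,b]=[-\ell,\ell]$ and $u=\La^C\sqrt\ell$, such a path exists with probability at most $C_m\La^Cn'^{-2/3}$. Hence
\[
v(n')\le C\log m\,\big(v(n'/m)+1\big)+C_m\La^Cn'^{1/3}.
\]
Choosing $m$ with $C\log m\le m^{1/3}/2$ gives $v(n)\le\La^Cn^{1/3}$. Lemma~\ref{lem:tail} gives the tail bound.
\end{proof}

\section{Positivity of $\kappa$}\label{app:pos}

The idea is to produce a near-tie between a path that gains from the defect and one that avoids it.

\begin{lem}\label{lem:tie}
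Let $g$ be small and $t\ge g^{-C}$. Let $Q\approx\log^C(1/g)$ be dyadic, and put $t'=Qt$. If a test defect has $p(t)=gt$ and is $(Cg,t')$-small, then
\[
\frac{p(2t')}{2t'}\ge g+g^2\exp(-\log^CQ).
\]
\end{lem}
\begin{proof}
Let $\mathcal X=D_{(-t',t']}(\pi)-\sum_JD_J(\pi)\ge0$, where the sum is over blocks of length $t$. We must bound $\bE[\mathcal X]$ from below. Measure time, space and height in units of $t'$, $t'^{2/3}$ and $t'^{1/3}$, and use the window $L=Q$ at time $0$. Errors of order $Q^Ce^{-Q^c}\le g^{10}$ can be ignored. Put $\La=\log^CQ$ and $\ell=100\La$, and normalize $h_0(0)=\hat h_0(0)=0$.

\emph{The inner event.} Let $x_1$ maximize $S_0$ on $[-1,1]$. Let $X\ge0$ be the pinned gain of $\pi_{0,x_1}$ on the last block before time $0$. Up to an ignorable event, $X$ is $\mathcal F_{0,1}$-measurable. We have $\bE_{0,1}[X]=(1+o(1))g/Q$. Outside a negligible event, $X\le\La gQ^{-1/3}$, and $X=0$ unless $|x_1|\le\La Q^{-2/3}$. So with $\delta=gQ^{-1/3}/(8\La)$, the event
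\[
\{X\ge\delta,\ |x_1|\le\La Q^{-2/3}\}
\]
has $\bE_{0,1}$-mass at least $Q^{-2/3}/(2\La)$.

The part where $S_0(x_1)-S_0(1)$ or $S_0(x_1)-S_0(-1)$ is below $\La^{-3}$ has mass at most $C\La^{-2}Q^{-2/3}$, and we remove it. We also require $|h_0|,|\hat h_0|\le\La$ on $[-1,1]$. Finally, we require the bounds (ii) and (iii) of Lemma~\ref{lem:std} for the two dual kernels, centered at $\ell$ and at $5\ell$. The remaining event lies in $\mathcal F_{0,1}$ and has $\Pb$-probability at least $1/Q$.

\emph{The outer event.} For $f=h_0$ and $f=\hat h_0$, require
\begin{equation}\label{eq:tube}
f(-2)\le-\ell^4,\qquad|f(x)|\le9\La+\tfrac18(x-6\ell)^+\quad\text{for }-1\le x\le L .
\end{equation}
Require also that $S_0\le S_0(x_1)$ on $[-L,L]\setminus[2\ell,3\ell]$, that $S_0(\pm L)\le S_0(x_1)-1$, and that
\begin{equation}\label{eq:gap}
0<\max_{[2\ell,3\ell]}S_0-S_0(x_1)<\delta/2 .
\end{equation}
Given the inner event, these conditions have probability at least $\delta e^{-\La^C}$.

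To see this, first impose all conditions except~\eqref{eq:gap}, with room to spare beyond $x=2$. Impose also that the difference in~\eqref{eq:gap} is at most $1$ in absolute value. This amounts to keeping the walks in tubes of width $\La^{-C}$ on $[-2,6\ell]$, and to a persistence event of probability $Q^{-C}$ beyond. So it costs $e^{-\La^C}$. Then vary the sum of the uncentered increments of $h_0$ on $[2,3]$ by at most $2$, keeping their ratios fixed. This sum has a Gamma law and is independent of the ratios. It shifts the difference in~\eqref{eq:gap} by the same amount, and its density changes by a factor of at most $e^{\La^C}$.

\emph{The geometry.} On both events, $\pi=\pi_{0,x_2}$ with $x_2\in[2\ell,3\ell]$, and $\cV(M)\ge c$. Up to an ignorable event, the dual geodesics considered next end to the left of $L$.

By~\eqref{eq:tube}, for each $\sigma\le1$ the dual geodesic from $(-\sigma,\ell)$ ends to the left of $2\ell$. Indeed, in~\eqref{eq:dual} the endpoint $\ell$ scores at least $-10\La$, while endpoints beyond $2\ell$ score at most $10\La-\ell/4$. By non-crossing, $\pi\ge\ell$ throughout $[-1,0]$.

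Seen from $(-1,5\ell)$, the endpoint $-2$ beats every endpoint in $[-1,L]$, and the endpoint $5\ell$ beats every endpoint in $[-1,3\ell]$. By monotonicity in the starting point, no dual geodesic from time $-1$ ends in $[-1,3\ell]$. So $\pi$ and $\pi_{0,x_1}$ agree at time $-1$.

The same conclusions hold for positive times. Up to an ignorable event, $D_J(\pi)=0$ for every block, since $\pi$ stays far from the diagonal. On the other hand, following $\pi_{0,x_1}$ gives $D_{(-1,1]}(\pi)\ge X-\delta/2\ge\delta/2$. Hence $\bE[\mathcal X]\ge\delta^2e^{-\La^C}$, which is the claim.
\end{proof}

\begin{prop}
We have $\kappa>0$.
\end{prop}
\begin{proof}
Suppose $\beta\le0$. Fix a small $g$ and a dyadic $\eta\approx g^{3c_0/2}$. By~\eqref{eq:cauchy} and Step 3 of the proof of Proposition~\ref{prop:second}, $B_t(\eta)\le\exp(-\log^c(1/g))$ for all large $t$.

Take $k$ large, a test defect with $p_k=g$, and $m=g^{-3/4}$. By~\eqref{eq:crude} and Corollary~\ref{cor:small}(c) with $\cL^2=\cL$, the following hold for $k\le j\le k+m$: $p_j\in[g,2g]$, the defect is $(Cg,2^j)$-small, and $|c_j-p_j|\le Cg^{3/2}$. So~\eqref{eq:B} gives
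\[
p_{k+m}-p_k\le Cmg^2\exp(-\log^c(1/g))+Cg^{3/2}.
\]
Repeated use of Lemma~\ref{lem:tie} gives
\[
p_{k+m}-p_k\ge mg^2\exp\big(-(\log\log(1/g))^C\big).
\]
Since $mg^2=g^{5/4}$, these bounds are incompatible for small $g$.
\end{proof}

\end{document}
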